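# On approximation by points of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the inequality of Ru and Vojta from rational points to algebraic points of degree at most $d$. On a variety of dimension $n$ the loss is a factor $2nd/(n+1)$. This is exact for curves, where it gives Wirsing's theorem, and within a factor $2$ of the truth in every dimension. No condition is imposed on the numerical classes of the divisors. We also prove Levin's conjectured bound $r>2dm$ for the degeneracy of integral points of degree at most $d$, provided any $n$ of the divisors at infinity meet properly. For ample divisors without common components on a surface we obtain finiteness under the same bound, which is then best possible.

## §0. Introduction and statements

Roth's theorem has two classical extensions. Wirsing [W] allowed the approximating number to vary among all algebraic numbers of degree at most $d$, with the exponent $2d$ in place of $2$. Schmidt's Subspace Theorem passes instead to higher dimension. Through the work of Corvaja and Zannier [CZ], Levin [L1] and Autissier [Au], it led to the inequality of Ru and Vojta [RV] for arbitrary divisors on a projective variety.

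Common generalizations have been obtained for divisors whose numerical classes are proportional, notably by Levin [L2]; see also [Z]. Here we treat arbitrary classes.

The main test for such a result is a conjecture of Levin [L1, §5.2]. Suppose that $r$ effective divisors of positive Iitaka dimension are removed from a projective variety, at most $m$ of them passing through any point. The conjecture says that *if $r>2dm$, no set of integral points of degree at most $d$ is Zariski dense, and if the divisors are ample, every such set is finite*. For ample divisors in arbitrary classes on a variety of dimension $n$, Levin proved finiteness when $r>2d^2mn$.

We fix some notation. Let $k$ be a number field and $S$ a finite set of places containing the archimedean ones. The absolute values $|\cdot|_v$ are normalized to satisfy the product formula, and each is extended to $\bar k$. Let $X$ be a geometrically integral projective variety over $k$, of dimension $n\ge1$. Divisors are Cartier, closed subschemes are nonempty and different from $X$, and both are defined over $k$.

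For a closed subscheme $Y$ we choose Weil functions $\lambda_v(Y,\cdot)\ge0$ (see [Si]). If $P\in X(\bar k)\setminus Y$ has degree $e$ over $k$ and conjugates $P^1,\dots,P^e$, we put
$$m_S(Y,P)=\frac1e\sum_{v\in S}\sum_{j=1}^e\lambda_v(Y,P^j).$$
For a divisor $L$, the analogous sum over all places is the height $h_L(P)$. A set of algebraic points outside an effective divisor $D$ is *integral* if $\lambda_v(D,P^j)\le c_v$ for $v\notin S$, with constants $c_v$ that vanish for almost all $v$. On such a set $m_S(F,P)=h_F(P)+O(1)$ for each effective divisor $F$ supported in $D$.

We say that the $Y_i$, $i\in I$, *meet properly* if the following holds for every $J\subset I$ and every $x\in\bigcap_{i\in J}Y_i$: some regular sequence in $\mathcal O_{X,x}$ splits into blocks, indexed by $J$, with the $i$-th block generating the ideal of $Y_i$. For divisors on a Cohen–Macaulay variety, this means that any $j$ of them meet in codimension at least $j$.

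For a big divisor $L$ put
$$\beta(L,Y)=\int_0^\infty\frac{\operatorname{vol}(\pi^*L-tE)}{\operatorname{vol}(L)}\,dt,$$
where $\pi$ is the blow-up along $Y$ and $E$ is its exceptional divisor.

**Theorem 1.** *Let $L$ be big and let $Y_1,\dots,Y_r$ meet properly. For every $d\ge1$ and $\epsilon>0$, the inequality*
$$\sum_{i=1}^r\beta(L,Y_i)\,m_S(Y_i,P)\le\Big(\frac{2n}{n+1}\,d+\epsilon\Big)h_L(P)$$
*holds for all points of degree at most $d$ outside a proper closed subset of $X$.*

For rational points the inequality holds with $1+\epsilon$ on the right. This is the theorem of [RV], extended to subschemes in [RW] and [V].

Concerning Levin's conjecture we prove the following.

**Theorem 2.** *Let $X$ be nonsingular, and let $D_1,\dots,D_r$ be effective divisors of positive Iitaka dimension, at most $m$ of which pass through any point. Assume that any $n$ or fewer of them meet properly. If $r>2dm$, then no integral set of points of degree at most $d$ on $X\setminus\bigcup D_i$ is Zariski dense.*

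For $d=1$, results of this kind are in [L1] for surfaces and in [Au] for ample divisors. In the ample case we have a quantitative form, which allows $X$ to be singular.

**Theorem 3.** *Let $D_1,\dots,D_r$ be ample effective divisors, at most $m$ of which pass through any point. Let $1\le p\le m$, and assume that any $p$ or fewer of them meet properly. For every $d\ge1$ and $\epsilon>0$,*
$$\sum_{i=1}^r\frac{m_S(D_i,P)}{h_{D_i}(P)}\le\frac{2dmn}{p}+\epsilon$$
*for all points of degree at most $d$ outside a proper closed subset of $X$.*

For $p=1$ the assumption is empty.

**Corollary 1.** *Let $D_1,\dots,D_r$ be ample effective divisors, at most $m$ of which pass through any point. Every integral set of points of degree at most $d$ on $X\setminus\bigcup D_i$ is finite in each of the following cases:*

*(i) $r>2dmn$;*

*(ii) $X$ is a surface, no two of the $D_i$ have a common component, and $r>2dm$.*

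Part (i) replaces $d^2$ by $d$ in Levin's theorem. Part (ii) is the conjectured bound, and it is sharp (Example 1.1). We do not prove the conjecture in its entirety: we have not removed the conditions on intersections from Theorem 2 and from part (ii).

All these results come from one statement about a single linear system. Let $V\subset H^0(X,L)$ be a nonzero subspace, and let $V^\tau$ consist of its elements lying in $H^0(X,\mathcal O(L)\otimes\mathcal I_Y^\tau)$. Writing $x_+=\max(x,0)$, we define
$$\beta_d(V,Y)=\sum_{\tau\ge1}\Big(1-d\,\frac{\dim(V/V^\tau)}{\dim V}\Big)_+ .$$

**Main Theorem.** *Let $L$ be a divisor, let $V\subset H^0(X,L)$ have dimension at least $2$, and let $Y_1,\dots,Y_r$ be closed subschemes. For every $d\ge1$ and $\epsilon>0$ there is a proper closed subset of $X$ outside which every point $P$ of degree $e\le d$ satisfies*
$$\frac1e\sum_{v\in S}\sum_{j=1}^e\max_I\sum_{i\in I}\beta_d(V,Y_i)\,\lambda_v(Y_i,P^j)\le(1+\epsilon)\,h_L(P).$$
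*Here $I$ ranges over the sets of indices for which the $Y_i$, $i\in I$, meet properly.*

For $d=1$ this recovers the Ru–Vojta inequality with no loss. The proof rests on the Subspace Theorem and is ineffective.

## §1. Remarks and examples

We first examine the constants.

**Example 1.1.** Let $\phi\in k(\mathbf P^1)$ have $d$ simple zeros and $d$ simple poles, all rational, and call these points $A_1,\dots,A_{2d}$. Suppose that there are infinitely many $S$-units. Their preimages under $\phi$ form an infinite integral set of points of degree at most $d$, on which
$$\sum_i m_S(A_i,P)=2d\,h(P)+O(1).$$
Thus Theorem 1 is exact for $n=1$. Repeating each $A_i$ $m$ times shows that Theorem 2 fails for $r=2dm$.

Next take $X=\mathbf P^1\times\mathbf P^{n-1}$, $L=\mathcal O(1,1)$ and $Y_i=A_i\times\mathbf P^{n-1}$, so that $\beta(L,Y_i)=1/2$. Pair the points above with rational points of $\mathbf P^{n-1}$ of negligible height, so as to get a dense set. This shows that in no dimension can the factor in Theorem 1 be lowered below $d$.

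Finally, view $\mathbf P^1$ as a line in $\mathbf P^2$, and draw $m\ge2$ general lines through each $A_i$. This gives $2dm$ lines, at most $m$ through any point, whose complement has an infinite integral set of points of degree at most $d$. So Corollary 1(ii) is sharp for every $d$ and every $m\ge2$.

**Example 1.2.** A point of degree $d$ gives a rational point on the $d$-th symmetric power of $X$. This reduction is used in [CZ], [L1] and [L2]. Its difficulty is that a dense set in $X$ need not give a dense set in the symmetric power, and on the closure the induced divisors may no longer meet properly.

In Example 1.1 the symmetric power of $\mathbf P^1$ is $\mathbf P^d$, and the $A_i$ give $2d$ hyperplanes in general position. Our points lie on a line, and the hyperplanes cut this line in only two points. The proof below needs no information about this closure.

We now compare with Vojta's height inequality for points of bounded degree. A proof of that inequality has recently been announced; we know of it only through its use in [M], and nothing here depends on it. It is stated in terms of the canonical class, a normal crossings divisor and the discriminant of $k(P)$. For normal crossings boundaries it often predicts degeneracy with fewer divisors than Theorem 2 requires. We know of no direct way to deduce from it the statements of §0, which involve no canonical class and allow the divisors arbitrary singularities. In higher codimension the Main Theorem can give more.

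**Example 1.3.** Let $Y_1,\dots,Y_r\subset\mathbf P^n$ be linear spaces of codimension $c$ that meet properly, and let $V_N$ be the space of forms of degree $N$. Counting monomials, we see that vanishing to order $tN$ along $Y_i$ imposes at most $\big(\binom nc t^c+o(1)\big)\dim V_N$ conditions. The Main Theorem therefore gives
$$\sum_i m_S(Y_i,P)\le\Big(\frac{c+1}{c}\Big(d\binom nc\Big)^{1/c}+\epsilon\Big)h(P)$$
outside a proper closed subset. Vojta's inequality on a blow-up, with the usual bound $(2d-2)h(P)+O(1)$ for the discriminant term, gives the constant $(n+2d-1)/c$. For $c\ge2$ and large $d$ this is weaker.

## §2. Tools: volumes and filtered vector spaces

Let $Z$ be a geometrically integral projective variety of dimension $n\ge1$. Let $L$ be a big divisor and $E$ a nonzero effective divisor on $Z$. Put
$$u(t)=\frac{\operatorname{vol}(L-tE)}{\operatorname{vol}(L)},\qquad \beta_d(L,E)=\int_0^\infty\big(1-d(1-u(t))\big)_+\,dt,$$
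so that $\beta_1=\beta$.

We use the following facts from [La, §2.2 and §11.4]. The volume of a big divisor is a limit. The volume function is continuous, and its $n$-th root is concave on the big cone. For nef $L$ and $E$ one has Siu's inequality
$$\operatorname{vol}(L-tE)\ge L^n-nt\,(L^{n-1}.E).$$

**Lemma 2.1.** *Let $V_N$ be linear systems on $X$, filtered by order of vanishing along $Y$. Assume that $\dim V_N\sim\operatorname{vol}(L)N^n/n!$, and that $\dim V_N^\tau\ge h^0(Z,NL-\tau E)$ for all $\tau$ beyond a fixed bound. Then, as $N$ runs through the factorials,*
$$\liminf\ \beta_d(V_N,Y)/N\ \ge\ \beta_d(L,E).$$

*Proof.* We have
$$\frac{\beta_d(V_N,Y)}{N}=\int_0^\infty\Big(1-d+d\,\frac{\dim V_N^{\lceil tN\rceil}}{\dim V_N}\Big)_+dt .$$
Fix $t>0$ and a rational $t'>t$. For large $N$ the number $t'N$ is an integer at least $\lceil tN\rceil$. So the quotient of dimensions has lower limit at least $u(t')$. Let $t'\to t$ and apply Fatou's lemma. ∎

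**Lemma 2.2.** *(a) We have $\beta_d(L,E)\ge\dfrac{n+1}{2nd}\,\beta(L,E)$.*

*(b) If $L$ is ample and $E$ is nef, then $\beta_d(L,E)\ge\dfrac{L^n}{2dn\,(L^{n-1}.E)}$.*

*Proof.* If $1-u(t)\le\alpha t$ for $0<t<1/(d\alpha)$, then $\beta_d\ge1/(2d\alpha)$. Hence (b) follows from Siu's inequality.

In (a) we may assume $d\ge2$. Write $\beta=\beta(L,E)$ and $\alpha=n/((n+1)\beta)$. Then $1/(d\alpha)\le\beta$, so it suffices to prove $1-u(t_0)\le\alpha t_0$ for $0<t_0<\beta$.

The function $g=u^{1/n}$ is at most $1$, and it is concave where it is positive, in particular near $t_0$. Write $g(t_0)=1-s$; we may assume $s>0$. Let $\ell(t)=1-s-\sigma(t-t_0)$ be a supporting line at $t_0$. Since $\ell(0)\ge1$, we have $\sigma\ge s/t_0$. From $g\le\min(1,\ell_+)$ we get
$$\beta\le t_0+\frac1\sigma\Big(\frac1{n+1}-s\Big).$$
The bracket is positive because $t_0<\beta$. Replacing $1/\sigma$ by $t_0/s$ gives $\beta\le t_0/((n+1)s)$. Therefore $1-u(t_0)\le ns\le\alpha t_0$. ∎

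A *weight* on a finite-dimensional $k$-vector space $U$ is a function $w:U\setminus\{0\}\to\mathbf R$ such that each set $U^{\ge c}=\{w\ge c\}\cup\{0\}$ is a subspace. A basis is *adapted* if it contains a basis of every $U^{\ge c}$. The weight of a vector is then the least weight of a basis element occurring in it.

Subspaces carry the restricted weight. In a quotient, a vector receives the largest weight of its lifts. On a tensor product we set
$$(U\otimes U')^{\ge c}=\sum_aU^{\ge a}\otimes U'^{\ge c-a}.$$
Then products of adapted bases are adapted, and their weights add. Passing to quotients of the factors does not lower the weight of a tensor.

Any two filtrations have a common adapted basis [CZ, Lemma 3.2]. So, given a subspace of $U$, some adapted basis of $U$ contains a basis of that subspace. It follows that forming tensor products commutes with restricting weights to subspaces.

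Suppose that $U$ carries a weight $w_v$ for each $v\in S$. For a subspace $W\ne0$, let $\mu(W)$ be the sum over $v\in S$ of the average of $w_v$ on a $w_v$-adapted basis of $W$. Put $\mu_{\max}(U)=\max_W\mu(W)$.

We need two known theorems. The first is due to Faltings and Wüstholz [FW, §4]; see also [An]. It is usually stated for semistable spaces, and the form below follows by taking Harder–Narasimhan filtrations.

**Tensor Product Theorem.** $\mu_{\max}(U\otimes U')=\mu_{\max}(U)+\mu_{\max}(U')$.

The second is due to Schmidt and Schlickewei; see [BG, Thm. 7.2.2]. We write $\|y\|_v=\max_l|y_l|_v$ and $H(y)=\prod_v\|y\|_v$.

**Subspace Theorem.** *Let $N\ge2$ and $\epsilon>0$. For $v\in S$ let $f_{v1},\dots,f_{vN}$ be independent linear forms on $k^N$. The nonzero $y\in k^N$ with*
$$\prod_{v\in S}\prod_{l=1}^N\frac{|f_{vl}(y)|_v}{\|y\|_v}<H(y)^{-N-\epsilon}$$
*lie in finitely many proper subspaces.*

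Together they allow us to test an approximation on a single tensor.

**Lemma 2.3.** *Let $U$ carry weights $w_v$ for $v\in S$, and put $w_v=0$ for $v\notin S$. Let $x_\nu:U\to k$ be a sequence of linear maps, let $h_\nu\to\infty$, and let $C>0$. Let $\rho_{\nu v}$ be real numbers, zero for almost all $v$ when $\nu$ is fixed, with $\sum_v\rho_{\nu v}=Ch_\nu$. Assume that for each nonzero $f\in U$*
$$\log|x_\nu(f)|_v\le\rho_{\nu v}-w_v(f)h_\nu+c_v(f)\qquad\text{for all }\nu,v,\tag{2.1}$$
*where $c_v(f)=0$ for almost all $v$.*

*Let $\Phi\in U^{\otimes M}$. Suppose that every infinite set of indices contains $\nu_1,\dots,\nu_M$ with $(x_{\nu_1}\otimes\dots\otimes x_{\nu_M})(\Phi)\neq0$. Then*
$$\sum_{v\in S}w_v(\Phi)\le MC.$$

*Proof.* Pass to an infinite subsequence for which the common kernel $U_0$ of the $x_\nu$ has maximal dimension. Replace $U$ by $U/U_0$. Inequality (2.1) persists. The image of $\Phi$ is nonzero and its weights have not decreased. By maximality, each nonzero $f\in U$ is now killed by only finitely many $x_\nu$.

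Let $W\subset U$ have dimension $N\ge1$. Let $y_\nu\in k^N$ be the vector of values of $x_\nu$ on a fixed basis of $W$. For $v\in S$ let $f_{v1},\dots,f_{vN}$ be a $w_v$-adapted basis of $W$. For large $\nu$ we have
$$\sum_{v\in S}\sum_l\log|x_\nu(f_{vl})|_v+N\sum_{v\notin S}\log\|y_\nu\|_v\ \ge\ -\epsilon\log H(y_\nu)-O(1).$$
This follows from the Subspace Theorem if $N\ge2$, and from the product formula if $N=1$.

By (2.1), the left side is at most $N(C-\mu(W))h_\nu+O(1)$, and $\log H(y_\nu)\le Ch_\nu+O(1)$. Letting $\nu\to\infty$ and then $\epsilon\to0$, we obtain $\mu(W)\le C$.

Thus $\mu_{\max}(U)\le C$, and the Tensor Product Theorem gives $\mu_{\max}(U^{\otimes M})\le MC$. Apply this to the line $k\Phi$. ∎

## §3. Proofs

We prove the Main Theorem first, and deduce the other statements from it.

Call a sequence in $X(\bar k)$ *generic* if every proper closed subset of $X_{\bar k}$ contains only finitely many of its terms. The same then holds for the conjugates of the terms. Since there are only countably many closed subsets, every dense set contains a generic sequence.

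Suppose that $h^0(X,L)\ge2$. Then $h_L\to\infty$ along every generic sequence of bounded degree. Indeed, a quotient $f$ of two independent sections is nonconstant and satisfies $h(f(P))\le h_L(P)+O(1)$ on a dense open set, so Northcott's theorem applies. Consequently, bounded error terms can be absorbed by changing $\epsilon$ and the exceptional set.

*Proof of the Main Theorem.* The strategy is as follows. Let $M=\dim V$. We take $M$ of the approximating points, choose one conjugate of each, and form the determinant of the values of a basis of $V$. At a given place, several rows belong to points close to the same $Y_i$, and this makes the determinant small. The product over all choices of conjugates is defined over $k$, and Lemma 2.3 bounds how small it can be. Averaging over independent choices of conjugates goes back to Wirsing [W]. The estimate for the determinant is of the kind familiar from the determinant methods of Laurent and of Bombieri and Pila.

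We regard the elements of $V$ as rational functions $s$ with $\operatorname{div}(s)+L\ge0$. Write $V_i^\tau$ for the filtration attached to $Y_i$, and $\beta_i=\beta_d(V,Y_i)$. Since $\beta_e\ge\beta_d$ for $e\le d$, it suffices to treat points of degree exactly $d$.

Suppose that the theorem is false. Take a generic sequence $P_\nu$ of points of degree $d$ violating the inequality, outside the $Y_i$ and the support of $L$. Put $h_\nu=h_L(P_\nu)$.

Each $k_v$ has only finitely many extensions of degree at most $d$. By compactness we may assume that, for all $v\in S$ and all $j$, the points $P_\nu^j$ converge in $X(\bar k_v)$. Let $x_{vj}$ be the point of the scheme $X$ under the limit. We may also assume that the sets $I$ attaining the maxima do not depend on $\nu$, and that all ratios $\lambda_v(Y_i,P^j_\nu)/h_\nu$ converge in $[0,\infty]$.

After discarding finitely many terms, we then find real numbers $t_{vji}\ge0$ such that
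$$\lambda_v(Y_i,P_\nu^j)\ge t_{vji}h_\nu,\qquad \sum_{v\in S}\sum_{j,i}\beta_it_{vji}>d,\tag{3.1}$$
and such that the $Y_i$ with $i\in I_{vj}:=\{i:t_{vji}>0\}$ meet properly. All these $Y_i$ pass through $x_{vj}$.

For each pair $(v,j)$ we need a suitable basis of $V$. The next lemma takes the place of the common basis for two filtrations in [CZ], and of the concavity theorem in [Au].

**Lemma 3.1.** *Let the $Y_i$, $i\in I$, meet properly and pass through $x$, and let $t_i>0$ for $i\in I$. Let $\ell$ be a local equation for $L$ at $x$. There exist a basis $s_1,\dots,s_M$ of $V$ and integers $b_{li}\ge0$ with the following properties.*

*(a) The element $\ell s_l$ belongs to the sum of the ideals $\prod_i\mathcal I_{Y_i,x}^{e_i}$ with $\sum_it_ie_i\ge\sum_it_ib_{li}$.*

*(b) If $b_{li}<\tau$, then the $l$-th element $\varphi_l$ of the dual basis vanishes on $V_i^\tau$.*

*Proof.* If $I$ is empty, any basis will do. Otherwise, embed $V$ in $A=\mathcal O_{X,x}$ by $s\mapsto\ell s$. Let $z=(z_1,\dots,z_c)$ be a regular sequence whose blocks generate the ideals of the $Y_i$. For $b\in\mathbf N^c$ let $|b|_i$ be its degree in the $i$-th block, and put $t(b)=\sum_it_i|b|_i$.

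Choose a $k$-linear complement $B$ to the ideal $(z)$ in $A$. For each $R$, the module $(z)^R/(z)^{R+1}$ is free over $A/(z)$ on the monomials of degree $R$. Hence there are unique $k$-linear maps $c_b:A\to B$ such that
$$a\equiv\sum_{|b|<R}c_b(a)z^b\pmod{(z)^R}\qquad\text{for all }a\in A\text{ and all }R.$$
By uniqueness, multiplication by a monomial in $z$ shifts these coefficients. So $c_b$ vanishes on $\mathcal I_{Y_i,x}^\tau$ whenever $|b|_i<\tau$.

By Krull's intersection theorem, the functionals $\theta\circ c_b|_V$, with $\theta\in B^*$, span $V^*$. List the $b$ in order of nondecreasing $t(b)$. For each $b$ in turn, select among these functionals a maximal set that is independent modulo those already selected. This produces a basis $\varphi_l=\theta_l\circ c_{b_l}$ of $V^*$. Put $b_{li}=|b_l|_i$. Then (b) holds.

Let $s_1,\dots,s_M$ be the dual basis of $V$. If $t(b)<t(b_l)$, each $\theta\circ c_b|_V$ is a combination of functionals selected before $\varphi_l$, so it vanishes at $s_l$. Thus $c_b(s_l)=0$ for such $b$. Taking $R$ with $R\min t_i\ge t(b_l)$ gives (a). ∎

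Fix $v\in S$ for the moment and omit it from the indices. For each $j$, apply the lemma at $x_j$ with the numbers $t_{ji}$, $i\in I_j$. We get a basis $s^j_l$, a dual basis $\varphi_l^j$ and integers $b^j_{li}$. Put $b^j_{li}=0$ for $i\notin I_j$, and give $s^j_l$ the weight
$$\omega^j_l=\sum_it_{ji}b^j_{li}.$$
Every element of the local ring at $x_j$ is bounded along the sequence $P^j_\nu$. So (a) and (3.1) yield
$$\log|s_l^j(P_\nu^j)|_v\le\lambda_v(L,P_\nu^j)-\omega_l^jh_\nu+O(1).\tag{3.2}$$

Let $\Delta\in V^{\otimes M}$ be a nonzero alternating tensor, that is, a determinant function on $M$-tuples in $V^*$. For $\mathbf j=(j_1,\dots,j_M)\in\{1,\dots,d\}^M$, let $\Omega(\mathbf j)$ be the weight of $\Delta$ when the $a$-th factor $V$ carries the weights $\omega^{j_a}_l$.

**Lemma 3.2.** *The average of $\Omega(\mathbf j)$ over all $\mathbf j$ is at least $\dfrac Md\sum_{j,i}\beta_it_{ji}$.*

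*Proof.* For $0\le y\le M$ put
$$G_i(y)=\sum_{\tau\ge1}\big(y-\dim(V/V_i^\tau)\big)_+ .$$
This function is convex, with $G_i(0)=0$ and $G_i(M/d)=M\beta_i/d$.

Suppose that $s^{j_1}_{l_1}\otimes\dots\otimes s^{j_M}_{l_M}$ occurs in $\Delta$. Its coefficient is $\Delta(\varphi^{j_1}_{l_1},\dots,\varphi^{j_M}_{l_M})$, so these $M$ functionals are independent.

Fix $i$ and $\theta>0$, and let $A_i(\theta)=\{a:t_{j_ai}>\theta\}$. By (b), the functionals with $a\in A_i(\theta)$ and $b^{j_a}_{l_ai}<\tau$ vanish on $V_i^\tau$. Being independent, they number at most $\dim(V/V_i^\tau)$. Therefore
$$\sum_{a\in A_i(\theta)}b^{j_a}_{l_ai}=\sum_{\tau\ge1}\#\{a\in A_i(\theta):b^{j_a}_{l_ai}\ge\tau\}\ \ge\ G_i(\#A_i(\theta)).$$
Integrating over $\theta$ and summing over $i$, the left side becomes the weight of the tensor considered. Hence
$$\Omega(\mathbf j)\ge\sum_i\int_0^\infty G_i(\#A_i(\theta))\,d\theta .$$

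Let $e_i(\theta)=\#\{j:t_{ji}>\theta\}$. The average of $\#A_i(\theta)$ over $\mathbf j$ is $e_i(\theta)M/d$. By Jensen's inequality, the average of $G_i(\#A_i(\theta))$ is at least $G_i(e_i(\theta)M/d)$. This is at least $e_i(\theta)G_i(M/d)$, because $G_i$ is convex, $G_i(0)=0$ and $e_i(\theta)$ is an integer. Finally $\int_0^\infty e_i(\theta)\,d\theta=\sum_jt_{ji}$. ∎

We now descend to $k$. Put $q=d^{M-1}$ and $T=(\operatorname{Sym}^qV)^{\otimes d}$. This is the space of polynomials in $d$ vector variables $\xi^1,\dots,\xi^d\in V^*$ that are homogeneous of degree $q$ in each. Let $U\subset T$ be the subspace of polynomials symmetric in the $\xi^j$.

For $v\in S$, the monomials in the coordinates $s^j_l(\xi^j)$ form a basis of $T$. Define $w_v$ on $T$ by declaring this basis adapted, the weight of a monomial being the sum of the $\omega^j_l$ over its factors. Then restrict $w_v$ to $U$.

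For $f\in U$ let $x_\nu(f)$ be the value of $f$ when $\xi^j$ is evaluation at $P^j_\nu$. By symmetry, $x_\nu(f)\in k$. Put
$$\rho_{\nu v}=q\sum_j\lambda_v(L,P^j_\nu),\qquad\text{so that}\qquad\sum_v\rho_{\nu v}=qd\,h_\nu .$$
For $v\in S$, inequality (2.1) follows from (3.2). For $v\notin S$ it follows from $\operatorname{div}(s)+L\ge0$ for $s\in V$.

Take $M$ groups of variables $\xi_a^1,\dots,\xi_a^d$, $1\le a\le M$, and define
$$\Phi=\prod_{\mathbf j}\Delta(\xi_1^{j_1},\dots,\xi_M^{j_M}).$$
This polynomial has degree $q$ in each $\xi_a^j$ and is symmetric within each group. So $\Phi\in U^{\otimes M}$. Its weight can be computed in $T^{\otimes M}$, by expanding in monomials, and is at least the sum of the weights of its $d^M$ factors. Lemma 3.2 gives
$$w_v(\Phi)\ge\sum_{\mathbf j}\Omega(\mathbf j)\ge Mq\sum_{j,i}\beta_it_{vji}.\tag{3.3}$$

It remains to check the nonvanishing condition of Lemma 2.3. Fewer than $M$ functionals on $V\otimes\bar k$ have a nonzero common zero $s$. Since our sequence is generic, $s$ vanishes at only finitely many of the $P^j_\nu$. So, inside any infinite set of indices, we can choose $\nu_1,\dots,\nu_M$ one after the other in such a way that, for every $\mathbf j$, the evaluations at $P^{j_1}_{\nu_1},\dots,P^{j_M}_{\nu_M}$ are independent. Then no factor of $\Phi$ vanishes.

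Lemma 2.3, with $C=qd$, now gives $\sum_vw_v(\Phi)\le Mqd$. By (3.3) we get $\sum_{v,j,i}\beta_it_{vji}\le d$, which contradicts (3.1). ∎

*Proof of Theorem 1.* Take $V_N=H^0(X,NL)$. Let $\pi$ be the blow-up along $Y_i$, with exceptional divisor $E$. For large $\tau$ we have $\pi_*\mathcal O(-\tau E)=\mathcal I_{Y_i}^\tau$. So Lemma 2.1 applies to the divisors $\pi^*L$ and $E$ on the blow-up. With Lemma 2.2(a) it gives
$$\liminf\frac{\beta_d(V_N,Y_i)}N\ge\frac{n+1}{2nd}\,\beta(L,Y_i).$$
Apply the Main Theorem to $NL$ and $V_N$ for a large factorial $N$, taking $I=\{1,\dots,r\}$. ∎

For the remaining theorems we record a consequence of the Main Theorem. Suppose that at most $m$ of the $Y_i$ pass through any point, and that any $p$ or fewer meet properly, where $p\le m$. Then at each point all but at most $m$ of the numbers $\beta_d(V,Y_i)\lambda_v(Y_i,\cdot)$ are below a fixed constant. The sum of the $p$ largest is therefore at least $p/m$ times the whole sum, up to $O(1)$. Hence
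$$\frac pm\sum_i\beta_d(V,Y_i)\,m_S(Y_i,P)\le(1+\epsilon)\,h_L(P)\tag{3.4}$$
for all points of degree at most $d$ outside a proper closed subset.

*Proof of Theorem 2.* Put $p=\min(m,n)$. For each $i$ choose a nonconstant $f_i\in k(X)$ regular outside $D_i$, and let $F_i$ be its divisor of poles. Any $p$ or fewer of the $F_i$ meet properly, and at most $m$ pass through a point. For a set $J$ of indices, let $\operatorname{rk}J$ be the transcendence degree of $k(f_i:i\in J)$.

We claim that $\operatorname{rk}J\le p$. Clearly $\operatorname{rk}J\le n$. Suppose that $m+1$ of the $f_i$ were algebraically independent. Then some valuation of $k(X)$, trivial on $k$, would be negative on all of them. Its centre on $X$ would lie on $m+1$ of the $F_i$, which is impossible.

Choose a nonempty $J$ maximizing $\#J/\operatorname{rk}J$, and put $n'=\operatorname{rk}J$. Then
$$\frac{n'}{\#J}\le\frac pr<\frac p{2dm}.\tag{3.5}$$
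Let $Z$ be the closure of the image of the rational map $(f_i)_{i\in J}$ from $X$ to $(\mathbf P^1)^J$. It has dimension $n'$. Let $H_i$ be the divisor on $Z$ where the $i$-th coordinate is $\infty$. It is nonzero, effective and nef.

For positive $a_i$ the class $L=\sum_{i\in J}a_iH_i$ is ample, and
$$L^{n'}=\sum_Bc_B\prod_{i\in B}a_i .$$
Here $B$ runs over the subsets of $J$ with $\#B=\operatorname{rk}B=n'$, and all $c_B$ are positive.

By the choice of $J$, we have $n'\,\#J'/\#J\le\operatorname{rk}J'$ for all $J'\subset J$, with equality for $J'=J$. By Edmonds's description of the base polytope of a matroid [E], these conditions say that the constant vector $(n'/\#J)_{i\in J}$ is a convex combination of the indicator vectors of the sets $B$. The weighted inequality of arithmetic and geometric means then shows that
$$\psi=\log L^{n'}-\frac{n'}{\#J}\sum_{i\in J}\log a_i$$
is bounded below. Viewed as a smooth function of $(\log a_i)\in\mathbf R^J$, it therefore has arbitrarily small gradient at suitable points. Its partial derivatives are
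$$\frac{n'a_i\,(L^{n'-1}.H_i)}{L^{n'}}-\frac{n'}{\#J}.$$
By (3.5), continuity and homogeneity, we can choose positive integers $a_i$ for which the first term is less than $p/(2dm)$ for every $i\in J$. Lemma 2.2(b) now gives
$$\beta_d(L,H_i)>\frac mp\,a_i\qquad(i\in J).$$

Put $F=\sum_{i\in J}a_iF_i$. The map from $X$ to $Z$ is dominant and is defined outside codimension $2$, and it pulls $H_i$ back to $F_i$. So it embeds $H^0(Z,NL)$ as a subspace $V_N$ of $H^0(X,NF)$. It sends $H^0(Z,NL-\tau H_i)$ to sections vanishing on $\tau F_i$. By Lemma 2.1 there exist $N$ and $\eta>0$ such that
$$\beta_d(V_N,F_i)\ge(1+2\eta)\,N\,\frac mp\,a_i\qquad(i\in J).$$
Inequality (3.4) yields $(1+2\eta)\,m_S(F,P)\le(1+\eta)\,h_F(P)+O(1)$ outside a proper closed subset.

On an integral set we have $m_S(F,P)=h_F(P)+O(1)$. So $h_F$ would be bounded along any generic sequence of degree at most $d$ in such a set. Hence no such sequence exists. ∎

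*Proof of Theorem 3.* Suppose that a generic sequence $P_\nu$ of degree at most $d$ violates the inequality. Heights attached to ample divisors are comparable. So we may assume that $h_{D_i}(P_\nu)/h_{D_1}(P_\nu)\to\eta_i$, with $0<\eta_i<\infty$.

Choose $L=\sum a_iD_i$ maximizing $L^n$ on the simplex defined by $a_i\ge0$ and $\sum a_i\eta_i=1$. For $s\ge0$ the divisor $(L+sD_i)/(1+s\eta_i)$ belongs to this simplex. Differentiating its self-intersection at $s=0$, we find
$$\frac{L^n}{(L^{n-1}.D_i)}\ge\frac{\sum_ja_j\eta_j}{\eta_i}\qquad(i=1,\dots,r).$$
Both sides are continuous and homogeneous of degree $1$ in the $a_j$. So, given $\eta>0$, we may take the $a_j$ to be nonnegative integers, at the cost of a factor $1+\eta$ in this inequality.

Apply (3.4) to $V=H^0(X,NL)$, for a large factorial $N$. Use Lemmas 2.1 and 2.2(b), together with
$$h_L(P_\nu)\sim\frac{\sum_ja_j\eta_j}{\eta_i}\,h_{D_i}(P_\nu).$$
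We obtain
$$\limsup_\nu\sum_i\frac{m_S(D_i,P_\nu)}{h_{D_i}(P_\nu)}\le(1+\eta)^3\,\frac{2dmn}p .$$
For small $\eta$ this is a contradiction. ∎

*Proof of Corollary 1.* Suppose that there is an infinite integral set of points of degree at most $d$. Let $X'$ be an irreducible component of its closure, of dimension $n'\ge1$. After enlarging $k$ we may assume that $X'$ is defined over $k$.

The $D_i$ restrict to ample effective divisors on $X'$. Along a generic sequence of our points in $X'$, each quotient $m_S(D_i,P)/h_{D_i}(P)$ tends to $1$. Theorem 3 on $X'$, with $p=1$, gives $r\le2dmn'$. This proves (i), and also (ii) when $n'=1$.

In (ii) it remains to treat $X'=X$. The normalization of $X$ is finite, and is an isomorphism over a dense open set. So we may assume that $X$ is normal, hence Cohen–Macaulay. Then any two of the $D_i$ meet properly. Also $m\ge2$, since two ample curves on a surface intersect. Theorem 3 with $n=p=2$ gives $r\le2dm$, a contradiction. ∎

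## References

[An] Y. André, On nef and semistable hermitian lattices, and their behaviour under tensor product, *Tohoku Math. J.* **63** (2011), 629–649.

[Au] P. Autissier, Sur la non-densité des points entiers, *Duke Math. J.* **158** (2011), 13–27.

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge Univ. Press, 2006.

[CZ] P. Corvaja, U. Zannier, On integral points on surfaces, *Ann. of Math.* **160** (2004), 705–726.

[E] J. Edmonds, Submodular functions, matroids, and certain polyhedra, in *Combinatorial Structures and their Applications*, Gordon and Breach, 1970, 69–87.

[FW] G. Faltings, G. Wüstholz, Diophantine approximations on projective spaces, *Invent. Math.* **116** (1994), 109–138.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.

[L1] A. Levin, Generalizations of Siegel's and Picard's theorems, *Ann. of Math.* **170** (2009), 609–655; arXiv:math/0503699.

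[L2] A. Levin, On the Schmidt subspace theorem for algebraic points, *Duke Math. J.* **163** (2014), 2841–2885.

[M] *Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces*, preprint, arXiv:2612.37749.

[RV] M. Ru, P. Vojta, A birational Nevanlinna constant and its consequences, *Amer. J. Math.* **142** (2020), 957–991.

[RW] M. Ru, J. T.-Y. Wang, The Ru–Vojta result for subvarieties, *Int. J. Number Theory* **18** (2022), 61–74.

[Si] J. H. Silverman, Arithmetic distance functions and height functions in Diophantine geometry, *Math. Ann.* **279** (1987), 193–216.

[V] P. Vojta, Birational Nevanlinna constants, beta constants, and Diophantine approximation to closed subschemes, *J. Théor. Nombres Bordeaux* **35** (2023), 17–61.

[W] E. Wirsing, On approximations of algebraic numbers by algebraic numbers of bounded degree, *Proc. Sympos. Pure Math.* **20** (1971), 213–247.

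[Z] G. Zhao, A generalized Schmidt's subspace theorem for algebraic points of bounded degree, preprint, arXiv:2502.08049.
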